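\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Assembly maps and limits of groups]{Assembly maps and limits of groups:\\
A $\gamma$-element in the presence of expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

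\begin{abstract}
We prove that equivariant $E$-theory is continuous in the group. It follows that the Dirac--dual Dirac method, carried out in $E$-theory, applies to groups which contain expanders. Every graphical small cancellation group has a $\gamma$-element there, and so does every group built from such groups by extensions and graphs of groups. For these groups the maximal assembly map and the assembly map of Baum, Guentner and Willett are split injective with all coefficients. As an application we obtain new cases of the strong relative Novikov property. We also prove the Baum--Guentner--Willett conjecture for all direct limits of a-T-menable groups, and show that its injectivity half passes to arbitrary direct limits. Finally, we show that the minimal exact group $C^*$-algebra can differ from the reduced one.
\end{abstract}

\maketitle

\section{Introduction}

We extend the Dirac--dual Dirac method to groups which contain expanders. Our starting point is the relative assembly map
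\[
\mu^\phi_{\rm geo}:K_*(B\phi)\to K_{*+1}(C_\phi)
\]
of Deeley and Goffeng \cite{DG}, which by \cite{Kub} agrees with that of Chang, Weinberger and Yu \cite{CWY}. Here $\phi:\Gamma_1\to\Gamma_2$ is a group homomorphism and $C_\phi$ is the mapping cone of the induced map of maximal group $C^*$-algebras. One says that $\phi$ has the \emph{strong relative Novikov property} if $\mu^\phi_{\rm geo}$ is rationally injective. This property controls relative higher signatures and positive scalar curvature on manifolds with boundary. The general criteria for it in \cite{Kub,DTXY}, and the variant in \cite{TXY}, rest on a $\gamma$-element for $\Gamma_2$. Such an element exists if $\Gamma_2$ embeds coarsely into Hilbert space \cite{Tu2}.

Groups containing expanders \cite{Gro,AD,Osa} have no such embedding, and for them the reduced theory breaks down. They violate the Baum--Connes conjecture with coefficients \cite{HLS}. Recently, a related construction produced a group whose reduced assembly map without coefficients is not rationally injective \cite{OAI1}; that group has no $\gamma$-element in $KK$-theory.

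Two conjectures survive these examples. To state them, recall that every crossed product functor $\tau$ for a group $G$ has an assembly map
\begin{equation}\label{tauassembly}
\mu_\tau:\Ktop_*(G;A)\to K_*(A\rtimes_\tau G).
\end{equation}
The first conjecture is the injectivity of $\mu_{\max}$, which gives the strong Novikov conjecture in the form used in \cite{DG}. The second is the conjecture of Baum, Guentner and Willett \cite{BGW}: $\mu_\cE$ is an isomorphism, where $\cE$ is the smallest exact and Morita compatible crossed product. For groups containing expanders, $\mu_\cE$ is treated in \cite{BGW} for particular coefficient algebras; see also \cite{WY}. We know of no earlier result on $\mu_\cE$ for such a group which covers all coefficients.

Both crossed products are exact, so both descend to equivariant $E$-theory. This is where we look for a $\gamma$-element. Let $\fG$ be the class of countable groups whose Dirac triangle splits in $E$-theory, and let $\fG_1\subseteq\fG$ be the class of those for which $\gamma=1$ (see Definition \ref{defgamma}). Our main result is the following.

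\begin{thm*}\label{intromain}
The class $\fG$ contains all graphical $C'(1/6)$ groups, the free Burnside groups of large odd exponent, and all groups which embed coarsely into Hilbert space. It is closed under subgroups, direct products, graphs of groups, and extensions with torsion-free quotient. In particular, it contains finitely presented groups which contain expanders.

If $G\in\fG$, then \eqref{tauassembly} is split injective, naturally in $A$, for every exact Morita compatible crossed product $\tau$. This includes $\tau=\max$ and $\tau=\cE$.
\end{thm*}

The injectivity of $\mu_{\max}$ for a direct limit of hyperbolic groups is a known consequence of the continuity of the maximal crossed product (compare \cite{HLS,BEL}). That argument gives no splitting, does not apply to $\cE$, and is not stable under extensions or amalgams. We replace it by a continuity theorem for the category $E^G$ itself, which appears below as Theorem \ref{continuity}.

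\begin{thm*}\label{introcont}
Let $G$ be the direct limit of countable groups $G_1\to G_2\to\cdots$, with arbitrary connecting homomorphisms. For all separable $G$-algebras $A$ and $B$, restriction gives an exact sequence
\[
0\to \varprojlim{}^1\,E^{G_i}(A,SB)\to E^G(A,B)\to\varprojlim E^{G_i}(A,B)\to 0.
\]
\end{thm*}

The difficulty is that the $\gamma$-element of $G_i$ is built from representations of $G_i$, and these do not satisfy the later relations of $G$. To get around this we use the algebras $c_0(G,A)\rtimes G_i$. They carry honest actions of $G$, they remember $G_i$-equivariant $E$-theory, and their limit is Morita equivalent to $A$. This is a form of the partial descent of Chabert and Echterhoff \cite{CE}. Besides it we use the framework of Meyer and Nest \cite{MN} and the continuity of $E$-theory in the algebra \cite{GHT}.

\subsubsection*{The Baum--Guentner--Willett conjecture} The same method gives permanence properties for the reformulated conjecture. They are proved in Theorems \ref{limits} and \ref{injlimits}.

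\begin{thm*}\label{introbgw}
\begin{enumerate}
\item The class $\fG_1$ contains all a-T-menable groups, has the closure properties listed in Theorem \ref{intromain}, and is closed under arbitrary direct limits. Every group in $\fG_1$ satisfies the Baum--Guentner--Willett conjecture with all coefficients.
\item Injectivity of $\mu_\cE$ with all coefficients passes to arbitrary direct limits. Hence it holds for every direct limit of hyperbolic groups, and it holds for all countable groups if it holds for all finitely presented ones.
\end{enumerate}
\end{thm*}

\subsubsection*{The strong relative Novikov property} Call a homomorphism \emph{tame} if the preimage of every finite subgroup belongs to $\fG_1$. Injective homomorphisms are tame, and so are homomorphisms with amenable or free kernel. The next result is proved in Subsection \ref{secrelative}. It extends the criterion of \cite{DTXY}, where the target embeds coarsely into Hilbert space and the preimages of finite subgroups are a-T-menable.

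\begin{thm*}\label{introrel}
Every tame homomorphism $\phi:\Gamma_1\to\Gamma_2$ with $\Gamma_2\in\fG$ has the strong relative Novikov property.
\end{thm*}

\subsubsection*{Comparison with the reduced algebra} It was asserted in \cite{BEW} that $C^*_\cE(G)=C^*_r(G)$ for all groups. The erratum to that paper left the question open; see the discussion in \cite[Section 1.2]{OAI1}. Combining our construction with the main theorem of \cite{OAI1}, we answer it in Subsection \ref{secreduced}.

\begin{thm*}\label{introred}
There is a finitely generated torsion-free group $G$ such that $K_0(C^*_\tau(G))\to K_0(C^*_r(G))$ is not injective for any exact Morita compatible crossed product $\tau$. In particular, $C^*_\cE(G)\neq C^*_r(G)$.
\end{thm*}

We should say what is not proved here. We do not decide whether $\mu_{\max}$ is injective for every group; the coarse analogue is false \cite{OAI2}. Nor do we prove that $\mu_\cE$ is surjective for the groups with expanders in Theorem \ref{intromain}. We do not know whether a group in $\fG_1$ can contain expanders.

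\subsection{Notation}
Groups are countable and discrete, and $C^*$-algebras are separable. An undecorated $\otimes$ or $\rtimes$ is maximal, and $C^*(G)=\C\rtimes G$. The compact operators are denoted by $\K$ and the suspension by $S$. For a homomorphism $\phi:H\to G$, we write $\phi^*A$ for a $G$-algebra $A$ viewed as an $H$-algebra, and we drop $\phi^*$ when no confusion can arise. A direct limit of groups is always the limit of a sequence $G_1\to G_2\to\cdots$. Its structure maps are $\phi_{ij}:G_i\to G_j$ and $\pi_i:G_i\to G$; they need not be injective or surjective. A full subcategory is \emph{localizing} if it is closed under isomorphisms, suspensions, cones and countable direct sums. It is then closed under retracts.

\section{The reformulated conjecture of Baum, Guentner, and Willett}

This section fixes the background. Everything in it is known or follows directly from the cited work.

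\subsection{Equivariant $E$-theory}
We use the following facts from \cite{GHT} and \cite{BD}.

\begin{enumerate}
\item[(E1)] The $G$-algebras are the objects of a triangulated category $E^G$ with countable direct sums. Every short exact sequence yields an exact triangle. The maximal tensor product makes $E^G$ symmetric monoidal, and it is exact and preserves direct sums in each variable. There is a canonical triangulated functor $KK^G\to E^G$ which preserves direct sums.
\item[(E2)] A functor from $H$-algebras to $G$-algebras which preserves short exact sequences, homotopies, direct sums and equivariant Morita equivalences induces a triangulated functor $E^H\to E^G$ preserving direct sums. Every morphism in $E^H$ is a composite of classes of equivariant $*$-homomorphisms and inverses of such classes. Hence naturality need only be checked on $*$-homomorphisms.
\item[(E3)] The inductive limit $A_\infty$ of any sequence of $G$-algebras $A_i$ is its homotopy colimit in $E^G$. Thus there is an exact sequence
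\[
0\to\varprojlim{}^1E^G(A_i,SB)\to E^G(A_\infty,B)\to\varprojlim E^G(A_i,B)\to0,
\]
and a homological functor which preserves direct sums preserves this limit.
\end{enumerate}

By a \emph{correspondence} from $A$ to $B$ we mean a countably generated $G$-Hilbert $B$-module on which $A$ acts equivariantly by compact operators. It defines a morphism $A\to B$ in $KK^G$, and hence in $E^G$. Composition is given by the interior tensor product.

\subsection{The Dirac triangle}
For a family $\cL$ of subgroups of $G$, let $\langle\cL\rangle\subseteq E^G$ be the localizing subcategory generated by the algebras $\Ind_L^GD$ with $L\in\cL$. Let $\cP_G$ be this subcategory for the family of finite subgroups. Let $\cN_G$ consist of the objects whose restriction to every finite subgroup is zero. We have
\begin{equation}\label{induction}
E^G(\Ind_L^GD,A)\cong E^L(D,A),\qquad (\Ind_L^GD)\otimes A\cong\Ind_L^G(D\otimes A).
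\end{equation}
It follows that $\cP_G$ and $\cN_G$ are tensor ideals, and that
\begin{equation}\label{orth}
E^G(B,A)=0\quad\text{and}\quad B\otimes A\cong0\qquad(B\in\cP_G,\ A\in\cN_G).
\end{equation}
For any homomorphism $\phi:H\to G$ we have
\begin{equation}\label{mackey}
\phi^*\cN_G\subseteq\cN_H,\qquad \phi^*\cP_G\subseteq\langle\phi^{-1}(F):F\subseteq G\text{ finite}\rangle .
\end{equation}
The first inclusion holds because $\phi$ maps finite subgroups to finite subgroups. For the second, decompose $\Ind_F^GD$ according to the $H$-orbits in $G/F$. In particular, restriction to a subgroup preserves $\cP$.

Meyer and Nest \cite{MN} construct an exact triangle
\begin{equation}\label{dirac}
P_G\to\C\to N_G\to P_G[1],\qquad P_G\in\cP_G,\quad N_G\in\cN_G .
\end{equation}
They work in $KK^G$, and we take the image in $E^G$. By \eqref{orth}, every object $A$ sits in just one triangle of this form, up to unique isomorphism. It is obtained by tensoring \eqref{dirac} with $A$.

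\subsection{Exact crossed products}
A crossed product functor $\tau$ assigns functorially to each $G$-algebra $A$ a completion $A\rtimes_\tau G$ lying between the maximal and the reduced one. It is \emph{exact} if it preserves short exact sequences. It is \emph{Morita compatible} if the untwisting isomorphism $(A\otimes\K_G)\rtimes G\cong(A\rtimes G)\otimes\K_G$ descends to it, where $\K_G=\K(\ell^2G\otimes\ell^2\mathbb N)$. We call $\tau$ \emph{admissible} if it has both properties. The maximal crossed product is admissible. There is a smallest admissible functor $\cE$, and every admissible functor descends to $E$-theory \cite{BGW}. The map $\mu_\tau$ is $\mu_{\max}$ followed by the map induced by the quotient. So if $\mu_\cE$ is injective, then $\mu_\tau$ is injective for all admissible $\tau$.

\begin{lemma}\label{assembly}
Let $\tau$ be admissible. Then $K^\tau(A):=K_*(A\rtimes_\tau G)$ is a homological functor on $E^G$ which preserves direct sums. The map $K^{\max}\to K^\tau$ is an isomorphism on $\cP_G$, and $\mu_\tau$ is isomorphic to the map $K^\tau(A\otimes P_G)\to K^\tau(A)$.
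\end{lemma}

\begin{proof}
By exactness $K^\tau$ is homological. Exactness also shows that the finite partial sums of a direct sum give ideals with dense union in the crossed product, so $K^\tau$ preserves direct sums. The objects on which $K^{\max}\to K^\tau$ is invertible form a localizing subcategory. It contains the algebras induced from finite subgroups, since for these the maximal and reduced crossed products agree. Finally, by \cite[Theorem 5.2]{MN}, $\Ktop_*(G;-)$ inverts the Dirac morphism of $A$, and assembly is an isomorphism on its source. This gives the last claim.
\end{proof}

\section{Change of groups in equivariant $E$-theory}

\subsection{The left adjoint of restriction}
Let $\phi:H\to G$ be any homomorphism and let $B$ be an $H$-algebra. Write $\delta_xb\in c_0(G,B)$ for the function with value $b$ at $x$ and $0$ elsewhere. Let $H$ act on $c_0(G,B)$ by $h(\delta_xb)=\delta_{\phi(h)x}h(b)$.

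\begin{define}
We set $\phi_!B:=c_0(G,B)\rtimes H$, with the $G$-action
\[
\rho_g(\delta_xb\,u_h)=\delta_{xg^{-1}}b\,u_h .
\]
\end{define}

The maximal crossed product is exact and preserves homotopies, direct sums and Morita equivalences. So $\phi_!$ induces a functor $E^H\to E^G$ by (E2).

\begin{prop}\label{adjunction}
The functor $\phi_!:E^H\to E^G$ is left adjoint to $\phi^*$.
\end{prop}

\begin{proof}
The unit $\eta_B:B\to\phi^*\phi_!B$ is the correspondence $\delta_e\cdot\phi_!B$. Here $b\in B$ acts by left multiplication with $\delta_eb$, and $h\in H$ acts by $\xi\mapsto u_h\rho_{\phi(h)}(\xi)$. This is equivariant because $u_h\rho_{\phi(h)}(\delta_eb)u_h^*=\delta_eh(b)$.

Let $\lambda$ and $\varrho$ be the left and right regular representations of $G$, and let $(A,\alpha)$ be a $G$-algebra. The counit $\varepsilon_A:\phi_!\phi^*A\to A$ is the correspondence $\ell^2G\otimes A$. Here $G$ acts by $\varrho\otimes\alpha$, and $\phi_!\phi^*A$ acts by
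\[
\delta_xa\mapsto e_{xx}\otimes\alpha_{x^{-1}}(a),\qquad u_h\mapsto\lambda_{\phi(h)}\otimes1 .
\]
Both constructions are natural for $*$-homomorphisms, and hence for all morphisms by (E2).

It remains to check the triangle identities. The composite $\phi^*\varepsilon_A\circ\eta_{\phi^*A}$ is the submodule $\C\delta_e\otimes A$ of $\ell^2G\otimes A$, with $h$ acting by $\lambda_{\phi(h)}\varrho_{\phi(h)}\otimes\alpha_{\phi(h)}$. Since $\lambda_g\varrho_g$ fixes $\delta_e$, this is the identity correspondence.

The composite $\varepsilon_{\phi_!B}\circ\phi_!\eta_B$ is the direct sum over $x\in G$ of the modules $(\delta_e\cdot\phi_!B)\otimes_{\rho_{x^{-1}}}\phi_!B$. Map the $x$-th summand onto $\delta_x\cdot\phi_!B$ by $\xi\otimes a\mapsto\rho_{x^{-1}}(\xi)a$. This identifies the sum with $\phi_!B$ as a Hilbert module, and we compare the three actions.
\begin{itemize}
\item The element $\delta_xb$ acts on the $x$-th summand through $\delta_eb$, and $\rho_{x^{-1}}(\delta_eb)=\delta_xb$.
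\item The unitary $u_h$ sends $\xi\otimes a$ in the summand $x$ to $u_h\rho_{\phi(h)}(\xi)\otimes a$ in the summand $\phi(h)x$. The image of the latter is $u_h\rho_{x^{-1}}(\xi)a$.
\item An element $g\in G$ sends $\xi\otimes a$ in the summand $x$ to $\xi\otimes\rho_g(a)$ in the summand $xg^{-1}$. The image of the latter is $\rho_g(\rho_{x^{-1}}(\xi)a)$.
\end{itemize}
So this composite is the identity correspondence as well.
\end{proof}

When $\phi=\mathrm{id}_G$, the representation defining $\varepsilon_A$ is the usual isomorphism $c_0(G,A)\rtimes G\cong\K(\ell^2G)\otimes A$. In that case $\varepsilon_A$ is a Morita equivalence.

\subsection{Continuity in the group}
Let $G=\varinjlim G_i$ and let $A$ be a $G$-algebra. Put
\[
A_i:=(\pi_i)_!\pi_i^*A=c_0(G,A)\rtimes G_i,\qquad A_\infty:=c_0(G,A)\rtimes G .
\]
There are $G$-equivariant maps $A_i\to A_j\to A_\infty$ which are the identity on $c_0(G,A)$ and apply $\phi_{ij}$, respectively $\pi_j$, to the group elements.

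\begin{lemma}\label{limitalgebra}
We have $\varinjlim A_i=A_\infty$. The composite of $A_i\to A_\infty$ with the Morita equivalence $A_\infty\to A$ is the counit for $\pi_i$.
\end{lemma}

\begin{proof}
All the maps are nondegenerate, since $c_0(G,A)$ contains an approximate unit for each algebra. A nondegenerate representation of $\varinjlim A_i$ is therefore a nondegenerate representation of $c_0(G,A)$ together with covariant unitary representations $U_i$ of $G_i$ satisfying $U_j\circ\phi_{ij}=U_i$. Such a family is the same as one covariant representation of $G$. This proves the first claim. The second is immediate from the formula for the counit.
\end{proof}

\begin{theorem}\label{continuity}
For all $G$-algebras $A$ and $B$, restriction gives an exact sequence
\[
0\to \varprojlim{}^1E^{G_i}(A,SB)\to E^G(A,B)\to\varprojlim E^{G_i}(A,B)\to 0.
\]
\end{theorem}

\begin{proof}
Apply (E3) to the sequence $(A_i)$. By Lemma \ref{limitalgebra}, its limit is isomorphic to $A$ in $E^G$. By Proposition \ref{adjunction}, $E^G(A_i,B)\cong E^{G_i}(A,B)$. The map $A_i\to A_j$ carries the unit for $\pi_i$ to the restriction of the unit for $\pi_j$. Hence the transition maps become the restrictions $\phi_{ij}^*$. Since $A_i\to A$ is the counit, the map $E^G(A,B)\to E^{G_i}(A,B)$ is $\pi_i^*$.
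\end{proof}

\begin{remark}
The proof does not carry over to $KK^G$. There the analogue of (E3) needs equivariant completely positive approximate sections of the maps $A_i\to A_\infty$, and we have no such sections.
\end{remark}

\subsection{Pulling back a crossed product}
Let $\phi:H\to G$ be a homomorphism and let $B$ be an $H$-algebra. The actions of $H$ and $G$ on $c_0(G,B)$ commute. Taking the crossed product by $G$ first gives
\[
\phi_!B\rtimes G\cong(\K(\ell^2G)\otimes B)\rtimes H\cong\K(\ell^2G)\otimes(B\rtimes H).
\]
Thus $B\rtimes H$ is the full corner cut out by $\delta_e$. The inclusion is $bu_h\mapsto\delta_eb\,u_hv_{\phi(h)}$, where the unitaries $v_g$ implement $\rho$. For a crossed product $\tau$ on $G$ we set
\[
B\rtimes_{\phi^*\tau}H:=\delta_e\,(\phi_!B\rtimes_\tau G)\,\delta_e .
\]

\begin{lemma}\label{pullback}
If $\tau$ is admissible, then $\phi^*\tau$ is an admissible crossed product for $H$. If $G=\varinjlim G_i$ and $A$ is a $G$-algebra, then
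\[
\varinjlim K_*(A\rtimes_{\pi_i^*\tau}G_i)\cong K_*(A\rtimes_\tau G),
\]
compatibly with the natural maps from $K_*(A\rtimes G_i)$.
\end{lemma}

\begin{proof}
The algebra $B\rtimes_{\phi^*\tau}H$ is a quotient of $B\rtimes H$. It surjects onto the corresponding corner of $c_0(G,B)\rtimes_r(H\times G)$, which is $B\rtimes_rH$. It is functorial and exact because $\phi_!$ and $\tau$ are. Untwisting gives $\phi_!(B\otimes\K_H)\cong\phi_!B\otimes\K_H$, with $G$ acting trivially on the last factor. Hence Morita compatibility is inherited from $\tau$.

The corner is full, so $K_*(A\rtimes_{\pi_i^*\tau}G_i)=K^\tau(A_i)$. By Lemmas \ref{assembly} and \ref{limitalgebra} and by (E3), the limit of these groups is $K^\tau(A)$. On maximal crossed products, the corner inclusion followed by the counit is the natural map $A\rtimes G_i\to A\rtimes G$. This gives the compatibility.
\end{proof}

\section{The $\gamma$-element in $E$-theory}

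\subsection{Definition and first permanence properties}
The following is the $E$-theoretic form of a criterion of Meyer and Nest \cite[Section 8]{MN}.

\begin{define}\label{defgamma}
A group $G$ belongs to $\fG$ if $E^G(A,B)=0$ for all $A\in\cN_G$ and $B\in\cP_G$. It belongs to $\fG_1$ if $\cN_G=0$, or equivalently if $\C\in\cP_G$, or equivalently if $\cP_G=E^G$.
\end{define}

\begin{lemma}\label{gamma}
A group $G$ belongs to $\fG$ if and only if the triangle \eqref{dirac} splits. In that case the projection $\gamma_G\in E^G(\C,\C)$ onto $P_G$ is unique, and $\mu_\tau$ is naturally split injective for every admissible $\tau$, with image $\gamma_GK^\tau(A)$. If $G\in\fG_1$, then $\gamma_G=1$ and $\mu_\tau$ is an isomorphism.
\end{lemma}

\begin{proof}
If $G\in\fG$, then $N_G\to P_G[1]$ vanishes, so $\C\cong P_G\oplus N_G$. The splitting is unique because $E^G(N_G,P_G)=0$.

Conversely, suppose the triangle splits and let $\gamma_G$ be the projection onto $P_G$. It acts on every object through the tensor product, and this action commutes with all morphisms. By \eqref{orth}, it acts as $1$ on $\cP_G$ and as $0$ on $\cN_G$. So every morphism from $\cN_G$ to $\cP_G$ is zero. The statements about $\mu_\tau$ follow from Lemma \ref{assembly}.
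\end{proof}

A $\gamma$-element in the usual sense splits \eqref{dirac} already in $KK^G$ \cite[Section 8]{MN}. Hence $\fG$ contains every group which embeds coarsely into Hilbert space \cite{Tu2}, and in particular every hyperbolic group. By the Higson--Kasparov theorem \cite{HK}, $\fG_1$ contains every a-T-menable group.

The next two statements adapt standard arguments from $KK$-theory \cite{CE,EM,Tu1}.

\begin{lemma}\label{family}
Let $\cL$ be a family of subgroups of $H$, and let $X\in\langle\cL\rangle$.
\begin{enumerate}
\item If $\cL\subseteq\fG$, then $E^H(A\otimes X,B)=0$ for all $A\in\cN_H$ and $B\in\cP_H$.
\item If $\cL\subseteq\fG_1$, then $X\in\cP_H$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases the objects $X$ with the stated property form a localizing subcategory, so we may take $X=\Ind_L^HD$. In case (1), \eqref{induction} identifies the group with $E^L(A\otimes D,B)$. This vanishes because $A\otimes D\in\cN_L$ and $B\in\cP_L$. In case (2) we have $D\in\cP_L$, and induction in stages gives $X\in\cP_H$.
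\end{proof}

\begin{prop}\label{permanence}
The following statements hold for $\fG$. The first two also hold with $\fG$ replaced throughout by $\fG_1$.
\begin{enumerate}
\item Let $\phi:H\to G$ be a homomorphism. If $G\in\fG$, and $\phi^{-1}(F)\in\fG$ for all finite $F\subseteq G$, then $H\in\fG$.
\item If $H$ acts on a tree with vertex and edge stabilizers in $\fG$, then $H\in\fG$.
\item If $\phi:H\to G$ is tame, then $\phi^*\cP_G\subseteq\cP_H$. If moreover $G\in\fG$, then $\phi^*\gamma_G=\gamma_H$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $A\in\cN_H$ and $B\in\cP_H$. Then $A\cong(A\otimes\phi^*P_G)\oplus(A\otimes\phi^*N_G)$. The first summand has no nonzero morphism to $B$, by \eqref{mackey} and Lemma \ref{family}(1). The element $\phi^*\gamma_G$ acts as $0$ on the second summand. It acts as $1$ on $B$, since $B\otimes\phi^*N_G\cong0$. Hence $E^H(A,B)=0$. For $\fG_1$, apply \eqref{mackey} and Lemma \ref{family}(2) to $\C\in\cP_G$.

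(2) Subdivide the tree, so that there are no inversions. The Dirac and dual Dirac elements of the tree have product equal to the Julg--Valette element, which is $1$; see \cite{JV,KS}, and \cite{Tu1} for trees which are not locally finite. Thus $\C$ is a retract in $KK^H$ of an extension of algebras which, up to suspension and Morita equivalence, are sums of algebras induced from stabilizers. So $\C\in\langle\cL\rangle$ for the family $\cL$ of stabilizers. Apply Lemma \ref{family} with $X=\C$.

(3) The inclusion follows from \eqref{mackey} and Lemma \ref{family}(2). It shows that the pullback of the Dirac triangle of $G$ is a Dirac triangle of $H$. If it splits, the splitting is unique by Lemma \ref{gamma}.
\end{proof}

Part (1) shows that both classes are closed under subgroups and under extensions with torsion-free quotient. It also covers direct products. Indeed, apply it first to the projection $K\times F\to K$ for $F$ finite, and then to $K\times G\to G$.

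\subsection{Direct limits}

\begin{theorem}\label{limits}
Let $G=\varinjlim G_i$.
\begin{enumerate}
\item If every $G_i$ belongs to $\fG_1$, then $G\in\fG_1$.
\item If every $G_i$ belongs to $\fG$ and every $G_i\to G_{i+1}$ is tame, then $G\in\fG$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $A\in\cN_G$. Then $\pi_i^*A\in\cN_{G_i}=0$ for all $i$. Theorem \ref{continuity} gives $E^G(A,A)=0$, so $A\cong0$.

(2) We first show that $\pi_i$ is tame. A composite of tame maps is tame, by Proposition \ref{permanence}(1) for $\fG_1$. So every $\phi_{ij}$ is tame. Let $F\subseteq G$ be finite. Since $F$ is finitely presented, it lifts isomorphically to a subgroup of some $G_{j_0}$ with $j_0\geq i$. Let $F_j\subseteq G_j$ be the image of this lift, for $j\geq j_0$. Two elements with the same image in $G$ have the same image in some $G_j$. Hence $\pi_i^{-1}(F)$ is the increasing union of the groups $\phi_{ij}^{-1}(F_j)$. These lie in $\fG_1$, and by part (1) so does their union.

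Now let $A\in\cN_G$ and $B\in\cP_G$. We have $\pi_i^*A\in\cN_{G_i}$, and $\pi_i^*B\in\cP_{G_i}$ by Proposition \ref{permanence}(3). As $G_i\in\fG$, the groups $E^{G_i}(A,B)$ and $E^{G_i}(A,SB)$ vanish for all $i$. Theorem \ref{continuity} gives $E^G(A,B)=0$.
\end{proof}

Part (1), together with Lemma \ref{gamma} and Proposition \ref{permanence}, proves Theorem \ref{introbgw}(1).

\subsection{An application to small cancellation groups}
Let $\Theta_1,\Theta_2,\dots$ be finite connected graphs with a reduced labelling by a finite set $T$. The group $G=\langle T\mid\Theta_1,\Theta_2,\dots\rangle$ has as relators the labels of all closed paths. A \emph{piece} is a labelled path which occurs in two different ways in $\bigsqcup\Theta_k$. The condition $C'(1/6)$ says that every piece in a simple cycle has less than a sixth of its length. A \emph{copy} of $\Theta_k$ is a label-preserving map from $\Theta_k$ to the Cayley graph $\mathcal C$ of $G$. Under the condition $C'(1/6)$, the following hold \cite{Oll,Gru}.

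\begin{enumerate}
\item[(S1)] The groups $G_i=\langle T\mid\Theta_1,\dots,\Theta_i\rangle$ are hyperbolic.
\item[(S2)] Every copy is embedded, and coning off all copies in $\mathcal C$ gives a contractible complex. Hence $H_1(\mathcal C)=\bigoplus_\Theta H_1(\Theta)$, the sum being over all copies.
\item[(S3)] Every simple cycle in $\mathcal C$ bounds a disc diagram whose faces are simple cycles in copies and whose interior arcs are pieces. If there is more than one face, then by Greendlinger's lemma \cite[Section V.4]{LS} two faces each meet the boundary in an arc longer than half their perimeter.
\end{enumerate}

The next proposition is a graphical version of the Cohen--Lyndon theorem \cite{CL}. We include a proof, since we do not want to assume that the sizes of the $\Theta_k$ grow quickly.

\begin{prop}\label{freekernel}
The kernel of $G_i\to G$ is free.
\end{prop}

\begin{proof}
The kernel is the fundamental group of the complex $Z$ obtained from $\mathcal C$ by coning off the copies of $\Theta_1,\dots,\Theta_i$. Let the \emph{height} of a point of the metric graph $\mathcal C$ be its distance from the identity. The height of an edge is the largest height of its points. Choose a spanning tree of $\mathcal C$ made of geodesics from the identity, and call an edge \emph{extra} if it is not in this tree.

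We claim that every extra edge $\epsilon$ lies on a simple cycle $z_\epsilon$ in some copy $\Theta(\epsilon)$, such that all other extra edges of $z_\epsilon$ have smaller height than $\epsilon$. Let $p$ be the highest point of $\epsilon$, which is an endpoint or the midpoint, and let $n$ be its height. The edge $\epsilon$ and the tree determine a simple cycle. This cycle consists of two descending geodesics from $p$ to a vertex $p'$. Fill it as in (S3).

If there is only one face, we take the cycle itself as $z_\epsilon$. Otherwise there are two long boundary arcs. Neither is geodesic, so one has $p$ in its interior and the other has $p'$ in its interior. Let $z_\epsilon$ be the boundary of the face at $p$. It consists of two descending paths from $p$, of lengths $a$ and $b$, and a path of length $c<a+b$ joining their lower ends. On the last path the height is at most $n-(a+b-c)/2<n$. The only edges of $z_\epsilon$ reaching height $n$ are therefore $\epsilon$ and, when $p$ is a vertex, the tree edge below $p$. This proves the claim.

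The extra edges give a free basis of $\pi_1(\mathcal C)$. Each $z_\epsilon$ crosses $\epsilon$ once, and otherwise crosses only lower extra edges. By induction on the height, the loops $z_\epsilon$, based along the tree, also form a free basis. Their classes form a basis of $H_1(\mathcal C)$. By (S2), those with $\Theta(\epsilon)=\Theta$ form a basis of $H_1(\Theta)$.

Fix a copy $\Theta$, and delete the edges $\epsilon$ with $\Theta(\epsilon)=\Theta$ in order of decreasing height. The graph stays connected, because $z_\epsilon$ is still present when $\epsilon$ is deleted. The number of deleted edges is the rank of $H_1(\Theta)$, so a spanning tree of $\Theta$ remains. By the same triangularity, the corresponding $z_\epsilon$ normally generate $\pi_1(\Theta)$. Thus $\pi_1(Z)$ is obtained from $\pi_1(\mathcal C)$ by killing part of a free basis, and it is free.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intromain}]
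The closure properties are Proposition \ref{permanence}, and the statement about $\mu_\tau$ is Lemma \ref{gamma}. It remains to treat the examples.

A homomorphism with free kernel is tame, since virtually free groups are a-T-menable. By Theorem \ref{limits}(2), $\fG$ therefore contains every direct limit of hyperbolic groups along maps with free kernels. By (S1) and Proposition \ref{freekernel}, this includes all graphical $C'(1/6)$ groups. Among them are Osajda's groups \cite{Osa}, which contain expanders isometrically.

The free Burnside groups of large odd exponent \cite{Cou} are direct limits of hyperbolic groups, and so are Gromov's groups in the form given in \cite{AD}. In both constructions each step is a geometric small cancellation quotient by a family of infinite cyclic or free subgroups. The kernel of such a step is a free product of members of the family \cite[Chapters 5 and 6]{DGO}, so it is free.

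Finally, Osajda's groups can be chosen recursively presented \cite{Osa}. The proof of Higman's theorem in \cite[Chapter 12]{Rot} embeds a recursively presented group in a finitely presented one, which is built from the given group and free groups by finitely many free products and HNN extensions. By Proposition \ref{permanence}, this finitely presented group lies in $\fG$.
\end{proof}

\subsection{The strong relative Novikov property}\label{secrelative}
We need two standard facts about an arbitrary homomorphism $\phi:\Gamma_1\to\Gamma_2$; see \cite{MV}. First, $\mu_{\max}:\Ktop_*(\Gamma)\to K_*(C^*(\Gamma))$ is natural with respect to $\phi$. Second, $K_*(B\Gamma)\to\Ktop_*(\Gamma)$ has a rational left inverse $q$ which is natural with respect to $\phi$. It is the map $\Ktop_*(\Gamma)\to K_*(\underline E\Gamma/\Gamma)$, followed by the inverse of the rational isomorphism $K_*(B\Gamma)\to K_*(\underline E\Gamma/\Gamma)$.

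\begin{proof}[Proof of Theorem \ref{introrel}]
By Proposition \ref{permanence}, $\Gamma_1\in\fG$ and $\gamma_{\Gamma_1}=\phi^*\gamma_{\Gamma_2}$. The maps $B\rtimes\Gamma_1\to B\rtimes\Gamma_2$ are natural in the $\Gamma_2$-algebra $B$. By (E2), they are natural for the morphism $\gamma_{\Gamma_2}$. Hence
\[
\phi_*\circ\gamma_{\Gamma_1}=\gamma_{\Gamma_2}\circ\phi_*\quad\text{on }K_*(C^*(\Gamma_1)).
\]

From now on all groups are tensored with $\Q$. Let $\mu_k:K_*(B\Gamma_k)\to K_*(C^*(\Gamma_k))$ be the assembly map for free actions. By Lemma \ref{gamma}, we can define $r_k:=q\circ\mu_{\max}^{-1}\circ\gamma_{\Gamma_k}$. These maps satisfy
\[
r_k\circ\mu_k=\mathrm{id},\qquad r_2\circ\phi_*=(B\phi)_*\circ r_1 .
\]

By \cite[Theorem 1 and Section 3.3]{DG}, the maps $\mu_1$, $\mu_2$ and $\mu^\phi_{\rm geo}$ form a map from the long exact sequence of $B\phi$ to that of $C_\phi$. Suppose that $\mu^\phi_{\rm geo}(x)=0$. The boundary of $x$ vanishes because $\mu_1$ is injective. So $x$ is the image of some $y\in K_*(B\Gamma_2)$. By exactness, $\mu_2(y)=\phi_*(w)$ for some $w\in K_*(C^*(\Gamma_1))$. Applying $r_2$ gives $y=(B\phi)_*r_1(w)$, and therefore $x=0$.
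\end{proof}

\section{Comparing completions}

\subsection{Injectivity for arbitrary direct limits}
Without tameness, the $\gamma$-elements of the groups $G_i$ need not be compatible. Injectivity nevertheless passes to the limit. For the maximal crossed product this is known, and the next lemma is a form of the continuity of $\Ktop$ proved in \cite{BEL}.

Let $G=\varinjlim G_i$, and abbreviate $P_i=P_{G_i}$ and $N_i=N_{G_i}$. By \eqref{orth} and \eqref{mackey}, there is a unique morphism $N_i\to\phi_{ij}^*N_j$ compatible with the maps from $\C$. For a $G$-algebra $A$, these morphisms make the groups
\[
O_i(A):=K_*\big((A\otimes N_i)\rtimes G_i\big)
\]
into a direct system.

\begin{lemma}\label{obstruction}
If $A\in\cP_G$, then $\varinjlim O_i(A)=0$.
\end{lemma}

\begin{proof}
The functor $\varinjlim O_i$ is homological on $E^G$ and preserves direct sums. So we may assume that $A=\bigoplus_{x\in G/F}A_x$ is induced from a finite subgroup $F$. By Green's imprimitivity theorem, $O_i(A)$ is generated by the images of the groups $K_*((A_x\otimes N_i)\rtimes L)$, where $L\subseteq G_i$ is the stabilizer of $x$. By continuity of $K$-theory, we may replace $L$ by its finitely generated subgroups $L'$.

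The image of $L'$ in $G$ is finite. So the kernel of $L'\to G$ is finitely generated, and it dies in $G_j$ for large $j$. Then $\phi_{ij}(L')$ is finite. The map from $K_*((A_x\otimes N_i)\rtimes L')$ to $O_j(A)$ factors through $K_*((A_x\otimes N_j)\rtimes\phi_{ij}(L'))$. This group vanishes because $N_j\in\cN_{G_j}$.
\end{proof}

\begin{theorem}\label{injlimits}
Let $G=\varinjlim G_i$. If $\mu_\cE$ is injective with all coefficients for every $G_i$, then it is injective with all coefficients for $G$.
\end{theorem}

\begin{proof}
Let $\tau$ be an admissible crossed product for $G$, let $A$ be a $G$-algebra, and put $A'=A\otimes P_G$. Suppose that $x\in K_*(A'\rtimes G)$ has zero image in $K_*(A\rtimes_\tau G)$. By Lemma \ref{assembly}, we must show that $x=0$.

Since $A'\rtimes G=\varinjlim A'\rtimes G_j$, the class $x$ comes from compatible classes $x_j\in K_*(A'\rtimes G_j)$, defined for large $j$. By Lemmas \ref{obstruction} and \ref{pullback}, we can choose $j$ so that $x_j$ has zero image both in $O_j(A')$ and in $K_*(A\rtimes_{\pi_j^*\tau}G_j)$.

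The first condition says that $x_j$ is the image of some $y\in K_*((A'\otimes P_j)\rtimes G_j)$. The morphism $A'\otimes P_j\to A\otimes P_j$ is invertible, because its cone $A\otimes\pi_j^*N_G\otimes P_j$ vanishes by \eqref{orth}. So $y$ is an element of $\Ktop_*(G_j;A)$. The second condition says that $\mu_{\pi_j^*\tau}(y)=0$. The functor $\pi_j^*\tau$ is admissible by Lemma \ref{pullback}, so its assembly map is injective by hypothesis. Hence $y=0$, and so $x=0$.
\end{proof}

Hyperbolic groups lie in $\fG$, and every countable group is a direct limit of finitely presented groups. So Theorem \ref{introbgw}(2) follows.

\subsection{The minimal exact and the reduced group algebra}\label{secreduced}
Let $\beta\in K_0(C^*(\Z^2))$ be the Bott generator. The following proposition is a case of the low degree theorem of Hanke and Schick \cite{HS} when $\tau=\max$. For finitely presented groups it is covered by the extension of that theorem to exotic completions in \cite{ABES}. We need it without finite presentation.

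\begin{prop}\label{torus}
Let $\iota:\Z^2\to G$ be a homomorphism, and suppose that some $c\in H^2(G;\Z)$ satisfies $\langle\iota^*c,[T^2]\rangle=1$. Then $\iota_*\beta$ has infinite order in $K_0(C^*_\tau(G))$ for every admissible $\tau$.
\end{prop}

\begin{proof}
Let $\phi:\tilde G\to G$ be the central extension defined by $c$, and let $z$ generate its kernel. The two generators of $\Z^2$ have lifts $u,v\in\tilde G$ with $uvu^{-1}v^{-1}=z^{\pm1}$. Put $D=\C\rtimes_{\phi^*\tau}\tilde G$. The central unitary $z$ makes $D$ an algebra over the circle. For a closed subset $J$ of the circle, let $D_J$ be the restriction of $D$ to $J$.

The kernel of $\phi_!\C\to c_0(G)\rtimes G$ is the ideal generated by $u_z-1$. Since $\tau$ is exact, the fibre $D_{\{1\}}$ is the corner of $(c_0(G)\rtimes G)\rtimes_\tau G$. As in Lemma \ref{pullback}, this gives $K_*(D_{\{1\}})\cong K_*(C^*_\tau(G))$, compatibly with the maps from $K_*(C^*(G))$. Moreover, $D_{\{1\}}$ is the inductive limit of the algebras $D_J$ as $J$ runs through shrinking arcs centred at $1$.

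For a short arc $J$, the unitaries $u$ and $v$ almost commute in $D_J$. So they have a Bott class $b\in K_0(D_J)$, and its image in the fibre at $1$ is $\pm\iota_*\beta$. By Exel's formula \cite{Exel}, every tracial state $\tr$ on $D_J$ satisfies
\[
\tr(b)=\pm\frac1{2\pi i}\tr(\log z).
\]

Suppose that $k\,\iota_*\beta=0$ with $k\geq1$. After shrinking $J$, we have $kb=0$ in $K_0(D_J)$. Choose a small $\theta\neq0$ with $e^{2\pi i\theta}\in J$. Extend the character $z\mapsto e^{2\pi i\theta}$ of $\langle z\rangle$ by zero to $\tilde G$. This is a positive definite class function. Its representation is induced from an amenable subgroup, so it is weakly contained in the regular representation. It therefore defines a tracial state on $D$, and this state factors through $D_J$. Evaluating it on $kb$ gives $k\theta=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{introred}]
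By \cite[Theorem 1.1]{OAI1}, there are a finitely generated torsion-free group $G$, an embedding $\iota:\Z^2\to G$ and a class $c\in H^2(G;\Z)$ such that $\langle\iota^*c,[T^2]\rangle=1$ and $\iota_*\beta=0$ in $K_0(C^*_r(G))$. By Proposition \ref{torus}, $\iota_*\beta$ is nonzero in $K_0(C^*_\tau(G))$ for every admissible $\tau$.
\end{proof}

\end{document}
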